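\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[british]{babel}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{nothm}{Theorem}
\newtheorem{nocor}[nothm]{Corollary}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{applem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Mer}{Mer}
\DeclareMathOperator{\Res}{Res}
\newcommand{\spe}{\mathbf{sp}}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
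\newcommand{\VV}{\mathbb{V}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ohat}{\widehat{\mathcal{O}}}
\newcommand{\OC}{\mathcal{O}\mathbb{C}_{\log}}
\newcommand{\afr}{\mathfrak{a}}
\newcommand{\gfr}{\mathfrak{g}}
\newcommand{\Mfr}{\mathfrak{M}}
\newcommand{\Tfr}{\mathfrak{T}}
\newcommand{\Xfr}{\mathfrak{X}}

\title[Algebraisable quotients of Rapoport-Zink spaces]{Arithmeticity of algebraisable quotients of Rapoport-Zink spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Mcal$ be a basic local Shimura variety for an adjoint $\Qp$-simple group $G$, and let $J$ be the inner form of $G$ which acts on it. Assume that $G$ and $J$ are isotropic. We prove that a lattice $\Gamma\subset J(\Qp)$ is arithmetic as soon as a component of $\Gamma\backslash\Mcal$ carries a single non-constant meromorphic function. This is a converse to the uniformisation theorem of Rapoport and Zink, and it shows that Mumford's construction of curves from arbitrary Schottky lattices has no analogue for these spaces. We also prove that the field of meromorphic functions on such a quotient is always finitely generated, of transcendence degree either zero or $\dim\Mcal$.
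\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The purpose of this paper is to prove a converse to the $p$-adic uniformisation theorem of Rapoport and Zink. That theorem describes the completion of an integral model of a Shimura variety along its basic Newton stratum as a finite union of quotients $\Gamma\backslash\Mfr$. Here $\Mfr$ is a Rapoport-Zink space and $\Gamma$ is a $p$-arithmetic subgroup of the group $J(\Qp)$ of self quasi-isogenies; \emph{cf.}\ \cite[Thm.~6.30]{RZ}, \cite{Kim}, \cite{ShenWu}. It is the basic case of the almost product structure of Newton strata, and it accounts for the basic term in Mantovan's formula \cite{Mantovan}, \cite{HK}. It also implies that $\Mfr$ is \emph{locally} algebraisable, which Hamacher and Kim need in order to apply Mieda's duality theorem \cite[\S4.4]{HK}.

The quotient $\Gamma\backslash\Mfr$ makes sense for every torsion-free lattice $\Gamma$, and all these quotients look alike locally. So one may ask which of them are \emph{globally} algebraisable. In other words, do Rapoport-Zink spaces uniformise anything besides Shimura varieties? For Drinfeld's half plane they do, as every quotient is a Mumford curve \cite{Mumford}. If $J$ is simple of rank at least two, all lattices are arithmetic by Margulis' theorem. But if $J$ has rank one, it contains uncountably many conjugacy classes of non-arithmetic lattices \cite{Lubotzky}. Modulo the centre, this is the situation for the supersingular loci of
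\begin{enumerate}
\item the Siegel modular varieties of genus two and three;
\item Hilbert modular varieties of even dimension at an inert prime;
\item Picard modular surfaces at an inert prime.
\end{enumerate}
It is also the situation for every isoclinic Barsotti-Tate group with exactly two simple isogeny factors.

Our setup is as follows. Let $(G,b,\{\mu\})$ be a local Shimura datum in the sense of \cite{RV}, with reflex field $E$. We assume that $G$ is adjoint and $\Qp$-simple, that $b$ is basic and that $\mu\neq1$. We write $J=J_b$. Let $(\Mcal_K)_{K\subset G(\Qp)}$ be the local Shimura variety over $\breve E$, and let $d$ be its dimension. There is no condition on $p$, on the ramification of $G$, or on its Dynkin type.

\begin{nothm}[\emph{cf.}\ Prop.~\ref{prop fg}, Thm.~\ref{thm main}]\label{intro main}
Assume that $G$ and $J$ are isotropic over $\Qp$. Let $\Gamma\subset J(\Qp)$ be a torsion-free lattice, let $L/\breve E$ be a finite extension, and let $U$ be a geometrically connected component of $(\Gamma\backslash\Mcal_K)_L$ for some level $K$. Suppose that $U$ carries a non-constant meromorphic function. Then
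\begin{enumerate}
\item $\Gamma$ is arithmetic;
\item the field of meromorphic functions on $U$ is finitely generated of transcendence degree $d$ over $L$.
\end{enumerate}
\end{nothm}

Here \emph{arithmetic} means that $\Gamma$ is commensurable with the group of $v$-integral points of a totally definite group $I$ over a totally real field $F'$, where $v$ is a place with $I(F'_v)\cong J(\Qp)$ and denominators are allowed only at $v$. These are the lattices which occur in $p$-adic uniformisation. Whenever the uniformisation theorem applies to such a lattice, the rational functions on the Shimura variety supply non-constant meromorphic functions.

\begin{nocor}[\emph{cf.}\ \S\ref{ssect consequences}]\label{intro cor}
Let $G$ and $J$ be isotropic, and let $\Gamma$ be a non-arithmetic torsion-free lattice.
\begin{enumerate}
\item No component of $\Gamma\backslash\Mcal_K$ is an open subspace of an algebraic variety.
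\item $\Gamma\backslash\Mcal_K$ has no non-zero meromorphic pluricanonical form of positive weight.
\item Let $\Mfr$ be a Rapoport-Zink space whose generic fibre is a local Shimura variety with adjoint datum $(G,b,\{\mu\})$, and suppose that $\Gamma$ lifts to the derived group of its group of self quasi-isogenies. Then no component of $\Gamma\backslash\Mfr$ with non-empty generic fibre is the completion of a separated $O_{\breve E}$-scheme of finite type along a closed subscheme of its special fibre.
\end{enumerate}
\end{nocor}

Mumford curves show that the hypothesis on $G$ cannot simply be dropped. We prove nothing about the other data with $G$ anisotropic, and we only treat functions defined over finite extensions of $\breve E$.

Let us explain the proof, together with the earlier ideas on which it draws. It has three steps.

First we show that $U$ is \emph{pseudoconcave}. The reason is that the non-basic Newton strata of the Hodge-Tate flag variety have codimension at least two. To use this at finite level, we approximate the Hodge-Tate period map modulo $p$, following Scholze \cite{Scholze}. Siegel's counting argument then bounds the field of meromorphic functions, as it does in the complex setting of Andreotti \cite{Andreotti} and in the formal setting of Hironaka and Matsumura \cite{HM}. The Hecke operators at $p$ turn one non-constant function into a tower of algebraic varieties with a birational action of a finite index subgroup of $G(\Qp)$.

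Next we view this tower over $\CC$. The logarithmic Riemann-Hilbert functor of Diao, Lan, Liu and Zhu \cite{DLLZ} provides a Higgs bundle, and we prove that its simple factors are stable. (Semistability of the Higgs bundles of $p$-adic representations goes back to Faltings \cite{Faltings}.) Mochizuki's theorem \cite{Mochizuki} then gives a locally symmetric metric, as in the uniformisation theorems of Simpson \cite{Simpson} and their logarithmic versions \cite{Deng}, \cite{CCP}. In contrast with those works we have no control of the boundary, and the metric need not be complete. We replace completeness by the symmetry of the tower, which produces an irreducible lattice in the product of a real and a $p$-adic group. Recognising a Shimura variety by the symmetries of a tower is an idea of Ihara, Cherednik and Kazhdan; \emph{cf.}\ \cite{Kazhdan}, \cite{Varshavsky}.

Finally, the lattice just obtained is arithmetic, so our varieties acquire Hecke correspondences away from $p$. In the work of Cherednik and Varshavsky on Drinfeld's space such correspondences are present from the outset, because $\Gamma$ is assumed to be arithmetic. We argue in the opposite direction. Infinitely many of them return to $U$, and they yield enough elements of the commensurator of $\Gamma$.

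The paper is organised as follows. In the first section we collect what we need about de Rham local systems and local Shimura varieties. The second section constructs formal models from Hodge-Tate maps and draws two consequences for algebraic varieties. The three steps above are carried out in the third, fourth and fifth sections. A root-theoretic estimate is deferred to the appendix.

\section{Review of de Rham local systems and local Shimura varieties}

Throughout, $G$ and $J$ are as in Theorem~\ref{intro main} and $k=\overline{\mathbb F}_p$. We denote by $L$ a finite extension of $\breve E$ which splits $G$, and we enlarge it whenever convenient. Let $C$ be the completion of $\overline L$. Rigid spaces are viewed as adic spaces, and $\spe$ denotes the specialisation map of a formal model. For a point $x$, let $r(x)$ be the transcendence degree over $k$ of the residue field of the valuation ring $k(x)^+$. The field of meromorphic functions on a smooth connected space $X$ is denoted by $\Mer(X)$.

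Write $G=\Res_{F/\Qp}G_0$ with $G_0$ absolutely simple. Then $F$ acts on $\gfr=\Lie G$, and $\gfr\otimes L=\bigoplus_\tau\gfr_\tau$, where $\tau$ runs through the embeddings of $F$. Let $\Sigma$ be the set of those $\tau$ for which $\mu$ acts non-trivially on $\gfr_\tau$.

Let $H$ be the image of $G^{\rm sc}(\Qp)$ in $G(\Qp)$. It is an open subgroup of finite index. As $G$ is isotropic, $H$ is non-compact and is simple as an abstract group; \emph{cf.}\ \cite[I.1.5, I.2.3]{Margulis}. We fix a $\Zp$-lattice $\gfr^\circ\subset\gfr$. From now on $K$ denotes a compact open subgroup of $H$ which preserves $\gfr^\circ$ and acts trivially on $\gfr^\circ/p^2$. Such a group is torsion-free.

\subsection{De Rham local systems}

All $\Qp$-local systems below admit a $\Zp$-lattice.

\begin{thm}[{\cite[Thms.~1.3, 3.9]{LZ}, \cite[Thms.~3.2.7, 3.2.12, \S3.4]{DLLZ}}]\label{thm RH}
Let $X$ be a smooth connected rigid space over $L$.
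\begin{enumerate}
\item A $\Qp$-local system on $X$ which is de Rham at one classical point is de Rham. De Rham local systems are stable under tensor operations and subquotients. The rule
\[
\LL\mapsto(\Ecal(\LL),\theta)\coloneqq(\gr D_{\rm dR}(\LL),\gr\nabla),\qquad\theta\colon\Ecal^i\to\Ecal^{i-1}\otimes\Omega^1_X,
\]
is an exact tensor functor to graded Higgs bundles, and it commutes with pull-back.
\item Let $X$ be the complement of a (possibly empty) simple normal crossings divisor in a smooth space $\overline X$. Let $\LL$ be de Rham with unipotent geometric monodromy along the boundary. Then $D_{\rm dR}(\LL)$ extends to a filtered logarithmic connection with nilpotent residues, whose graded is a vector bundle. We still denote the latter by $\Ecal(\LL)$. The extension commutes with tensor products and pull-back.
\item In the situation of (2), there is a functorial isomorphism
\[
\bigoplus_i\Ecal^i(\LL)\otimes\OC(-i)\cong\LL\otimes\OC
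\]
on the pro-Kummer \'etale site of $\overline X$, compatible with Higgs fields and tensor products. The sheaf $\OC$ is locally a polynomial algebra over $\Ohat$, and $\Ohat$ is the kernel of its Higgs field.
\end{enumerate}
\end{thm}

By (1), the Higgs field of a geometrically constant local system vanishes. If $X$ is an algebraic variety and $\LL$ is associated to a $K$-torsor on it, then the unipotence in (2) is automatic. Indeed the local monodromy is quasi-unipotent by Grothendieck's argument, and $K$ acts trivially on $\gfr^\circ/p^2$.

Suppose that $\LL$ is associated to a pro-\'etale $K$-torsor on $X$ and to a representation $R$ of $G$. Let $\overline X_\infty=\varprojlim\overline X_n$ be the tower formed by the normalisations of $\overline X$ in the finite layers of the torsor, taken over all finite extensions of $L$. Let $\Lcal\subset\Ecal^i(\LL)$ be a line subbundle killed by $\theta$. Taking kernels of Higgs fields in (3), we get a map $\Lcal\otimes\Ohat\to R\otimes\Ohat$ on $\overline X_\infty$. It is locally split, as one sees by setting the variables of $\OC$ equal to zero. Hence it defines a $K$-equivariant map
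\begin{equation}\label{eq sL}
s_\Lcal\colon\overline X_\infty\to\PP(R)\quad\text{with}\quad s_\Lcal^\ast\Ocal(1)\cong\Lcal^{-1}\otimes\Ohat,
\end{equation}
where $\PP(R)$ is the space of lines in $R$.

We call a $K$-torsor de Rham if its adjoint local system is de Rham, and we then write $\Ecal=\bigoplus_\tau\Ecal_\tau$ for the Higgs bundle of the latter. This is a bundle of graded semisimple Lie algebras. For a tangent vector $\xi$ the operator $\theta(\xi)$ is a derivation of degree $-1$. So $\theta(\xi)=\ad\KS(\xi)$ for a unique map $\KS\colon T_X\to\Ecal^{-1}$.

\begin{defn}
A de Rham $K$-torsor on $X$ is \emph{versal} if the grading of $\Ecal$ has type $\mu$ and $\KS$ is an isomorphism on $X$. Its \emph{Hodge-Tate map} is
\[
s\coloneqq s_{\det\Ecal^{-1}}\colon\overline X_\infty\to\PP(\textstyle\bigwedge^d\gfr).
\]
A point $x\in X_C$ is \emph{distinguished} if, for a lift $\tilde x$ to the tower, the closure of $\spe(s(\tilde x))$ in $\PP(\bigwedge^d\gfr^\circ)_k$ has dimension at least $d$.
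\end{defn}

The last condition does not depend on $\tilde x$. The Hodge-Tate map and the set of distinguished points are compatible with \'etale pull-back and with isomorphisms of $K$-torsors defined over $L$. A distinguished point has $r(x)=d$, so it lies on no closed analytic subset of smaller dimension.

\subsection{Local Shimura varieties and their quotients}\label{ssect LSV}

We use the following facts. The sign of $\mu$ is normalised so that (a) holds.

\begin{enumerate}
\item[(a)] The spaces $\Mcal_K$ are smooth and partially proper. Their limit $\Mcal_\infty$ carries commuting continuous actions of $G(\Qp)$ and $J(\Qp)$. The period map $\Mcal_K\to\Fcal$ to the flag variety is \'etale, and $\Mcal_\infty$ is a $G(\Qp)$-torsor over its image $\Fcal^a$, the admissible locus. The $K$-torsor $\Mcal_\infty\to\Mcal_K$ is de Rham, with trivial connection and with filtration given by the period map. In particular it is versal. See \cite[Lectures~23, 24]{SW} and \cite[\S\S2.5--2.6]{PR}.
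\item[(b)] The map $s$ is the Hodge-Tate period map to the flag variety $\check\Fcal$ of the dual datum, embedded in $\PP(\bigwedge^d\gfr)$ by taking nilradicals. It makes $\Mcal_\infty$ a $J(\Qp)$-torsor over the admissible locus $\check\Fcal^a$ of the dual datum, in which the roles of $G$ and $J$ are exchanged \cite[Cor.~23.3.2]{SW}.
\item[(c)] The geometric components of $\Mcal_\infty$ form a torsor under $G(\Qp)/H$. This is \cite[Thm.~1.2]{GLX}, which applies because $(b,\mu)$ is Hodge-Newton irreducible. In particular $\Fcal^a$ is geometrically connected, and by duality so is $\check\Fcal^a$.
\item[(d)] The complement of $\Fcal^a$ is a finite union of Newton strata, which are stable under specialisation. They are indexed by classes $b'\neq1$ in $B(G)$ with trivial Kottwitz invariant, and the stratum of $b'$ has Krull dimension $d-\langle2\rho,\nu_{b'}\rangle$ \cite[Prop.~5.3]{CFS}. The same holds for $\check\Fcal$, with $J$ in place of $G$.
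\end{enumerate}

\begin{lem}\label{lem big open}
Let $\Fcal'$ be $\Fcal$ or $\check\Fcal$. Every point $x\in\Fcal'$ with $r(x)\geqslant d-1$ is admissible. For any finite morphism $q\colon\Fcal'\to\PP^d$ there is an open subset $W\subset\PP^d_k$, with complement of codimension at least two, such that $q^{-1}(\spe^{-1}W)$ consists of admissible points.
\end{lem}
\begin{proof}
As $\Fcal'$ is proper, $x$ has a chain of specialisations of length $r(x)$, all in the stratum of $x$. By (d) and Lemma~\ref{lem appendix}, the non-admissible strata have dimension at most $d-2$. This proves the first claim. The non-admissible locus is closed, and $\spe\circ q$ is a closed map. By the first claim the image has dimension at most $d-2$, and we let $W$ be its complement.
\end{proof}

We fix a geometric component $\Mcal^+_\infty$, which we may assume to be defined over $L$. It is an $H$-torsor over $\Fcal^a$, and a torsor over $\check\Fcal^a$ under an open subgroup $J^+\subset J(\Qp)$ of finite index. Put $\Mcal^+_K=\Mcal_\infty^+/K$.

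Lattices in $J(\Qp)$ are cocompact, finitely generated, and Zariski dense in $J$; \emph{cf.}\ \cite[II.4, IX.3]{Margulis}. In proving Theorem~\ref{intro main} we may pass to finite covers of $U$. So we assume $\Gamma\subset J^+$ and put
\[
U_K\coloneqq\Gamma\backslash\Mcal^+_K .
\]
By (b), the group $J^+$ acts properly on $\Mcal_K^+$, so $\Gamma$ acts freely and properly discontinuously. Hence $U_K$ is a smooth, partially proper, geometrically connected rigid space with a versal $K$-torsor. The group $H$ acts on the tower $(U_K)_K$. The Hodge-Tate map from the limit of this tower to $\check\Fcal^a$ is surjective and quasi-compact, being a fibre bundle with profinite fibre $\Gamma\backslash J^+$.

\section{Formal models attached to Hodge-Tate maps}

\subsection{Approximation at finite level}

Formal models are flat and topologically of finite type over the ring of integers. We call a model \emph{good} if it is normal and has reduced special fibre.

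\begin{lem}\label{lem approx}
Let $\overline X_\infty=\varprojlim\overline X_n$ be a tower as in \eqref{eq sL}, with $\overline X$ quasi-compact and separated. Let $\Ncal$ be a line bundle on $\overline X$. Let $t_0,\dots,t_N$ be sections which generate $\Ncal\otimes\Ohat$ on $\overline X_\infty$, and let $t\colon\overline X_\infty\to\PP^N$ be the map they define. Then for some $n$ there are a good model $\Xfr$ of $\overline X_n$, a line bundle $\mathfrak N$ on $\Xfr$ extending $\Ncal$, and a morphism $\bar t\colon\Xfr_k\to\PP^N_k$ such that
\[
\bar t^\ast\Ocal(1)\cong\mathfrak N_k\quad\text{and}\quad\bar t\circ\spe=\spe\circ t .
\]
The last identity also holds on residue fields.
\end{lem}
\begin{proof}
Let $x=(x_n)$ be a point of $\overline X_\infty$. The value of a section of $\Ohat$ at a geometric point over $x$ is invariant under the absolute Galois group of the completion of $\bigcup_nk(x_n)$. By the Ax-Sen-Tate theorem \cite{Ax} it lies in this completion. So it can be approximated at $x$ by functions defined near $x_n$ for large $n$.

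Thus near some $x_n$ we find a generator $e$ of $\Ncal$ and functions $f_0,\dots,f_N$, one of which is $1$, such that
\[
|f_i|\leqslant1\quad\text{and}\quad|t_i/e-f_i|\leqslant|p|
\]
at $x$ for all $i$. These inequalities persist on an open neighbourhood of $x$. By quasi-compactness we get a finite affinoid covering of some $\overline X_n$ with such data on each member. The transition functions $e/e'$ have absolute value one, and $|f_i-f_i'e'/e|\leqslant|p|$ on overlaps.

By Raynaud's theorem and the reduced fibre theorem \cite{BLR}, after a finite extension of the ground field this covering comes from an open covering of a good model $\Xfr$. On a good model, functions bounded by one are regular, and those bounded by $|p|$ vanish on the special fibre. So the generators $e$ define $\mathfrak N$, and the $f_ie$ glue to sections which generate $\mathfrak N_k$. They define $\bar t$.
\end{proof}

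\subsection{Versal torsors on algebraic varieties}

Let $V$ be a smooth, geometrically connected, quasi-projective variety over $L$ with a versal $K$-torsor whose geometric monodromy group is open in $K$. Choose a smooth projective compactification $\overline V$ with simple normal crossings boundary.

\begin{prop}\label{prop finite}
The set of distinguished points of $V_C$ is finite.
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem approx} to the Hodge-Tate map of $\overline V$, using a basis of $\bigwedge^d\gfr^\circ$. A lift of a distinguished point to $\overline V_n$ specialises to a point of $\Xfr_k$ whose closure has dimension $d$. This is one of the finitely many generic points, and exactly one point specialises to each of them.
\end{proof}

\begin{prop}\label{prop stable}
For every $\tau$, the logarithmic Higgs bundle $\Ecal_\tau$ on $\overline V_{\overline L}$ has vanishing rational Chern classes, and it is slope stable for every polarisation.
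\end{prop}
\begin{proof}
The Chern classes vanish because $\Ecal_\tau$ is the graded of a logarithmic connection with nilpotent residues.

Let $\Ecal'\subset\Ecal_\tau$ be a $\theta$-stable subsheaf of rank $m$, with $0<m<\dim\gfr_\tau$. We have to show that $\deg\Ecal'<0$. Passing to the associated graded subsheaf and then saturating, we may assume that $\Ecal'$ is graded and saturated. Let $B\subset\overline V$ be a general complete intersection curve. It is transversal to the boundary, $\Ecal'$ is a subbundle along it, and the geometric monodromy group of $B\cap V$ is still open by the Lefschetz theorem.

As $\theta$ is nilpotent, it kills the line subbundle $\Lcal=\det\Ecal'|_B$ of $\bigwedge^m\Ecal|_B$. So \eqref{eq sL} gives a map $s_\Lcal\colon B_\infty\to\PP(\bigwedge^m\gfr)$. We apply Lemma~\ref{lem approx} to it, using an arbitrary basis of $\bigwedge^m\gfr\otimes\overline L$. On a model of a finite cover of $B$, the bundle $\Lcal^{-1}$ then extends to a line bundle whose reduction is globally generated. Hence $\deg\Lcal\leqslant0$. If equality holds, then $\bar s_\Lcal$ is constant on each connected component of the special fibre.

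Suppose that equality holds. Two distinct $C$-points of a projective space have distinct reductions in a suitable basis over $\overline L$. Since the basis was arbitrary, $s_\Lcal$ is constant on the $C$-points of a connected component of $B_\infty$. By equivariance its value is a line fixed by an open subgroup of $K$, and hence by $G$. By Theorem~\ref{thm RH}(3) this line is the determinant of an $m$-dimensional subspace of $\gfr_\tau\otimes C$. That subspace is a non-zero proper ideal of a simple Lie algebra, which is absurd.
\end{proof}

\section{Meromorphic functions on the quotient}

\subsection{Pseudoconcavity}

\begin{defn}
A smooth, geometrically connected rigid space $X$ of dimension $d$ over $L$ is \emph{pseudoconcave} if the following exist:
\begin{enumerate}
\item a quasi-compact open subspace $T\subset X$ with a good model $\Tfr$;
\item an open subset $W\subset\PP^d_k$ whose complement has codimension at least two;
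\item a proper surjective morphism $\pi\colon\Tfr_k\to W$.
\end{enumerate}
\end{defn}

For an effective divisor $Z$ on $X$ we put $\mathscr L(Z)=\{f\in\Mer(X)\mid\dv f+Z\geqslant0\}$.

\begin{lem}\label{lem Siegel}
Let $X$ be pseudoconcave.
\begin{enumerate}
\item There is an additive function $\deg$ from effective divisors on $X$ to non-negative integers such that $\dim_L\mathscr L(Z)\leqslant\binom{\deg Z+d}{d}$.
\item If $f_1,\dots,f_d\in\Mer(X)$ are algebraically independent, then $\Mer(X)$ is a finite extension of $L(f_1,\dots,f_d)$.
\end{enumerate}
\end{lem}
\begin{proof}
For a prime divisor $Z$ on $T$, let $\spe(Z)$ be the $(d-1)$-cycle of the special fibre of its flat closure in $\Tfr$. We extend this linearly and apply it to divisors on $X$ by restriction. The degree identifies the divisor class group of $W$ with $\mathbb Z$. Put $\deg Z=\deg\pi_\ast\spe(Z)$.

Let $\varpi$ be a uniformiser of $L$ and let $f\in\Mer(X)^\times$. For each irreducible component $Y$ of $\Tfr_k$, multiply $f$ by the power of $\varpi$ which makes it a unit at the generic point of $Y$, and let $\bar f_Y\in k(Y)^\times$ be the reduction. Then
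\begin{equation}\label{eq tame}
\spe(\dv f)=\sum_Y\dv\bar f_Y .
\end{equation}
Indeed, this is the reciprocity law for the tame symbols of the pair $(f,\varpi)$ on the two-dimensional local rings of $\Tfr$; \emph{cf.}\ \cite[Tag 0EAX]{Stacks}. As $\pi$ is proper, it follows that $\pi_\ast\spe(\dv f)$ has degree zero.

Fix a component $Y$ which dominates $W$. Choose a closed point $y\in Y$ outside the support of $\spe(Z)$, at which $\Tfr_k$ is smooth and $\pi$ is quasi-finite. Let $0\neq f\in\mathscr L(Z)$. The cycle $c=\spe(\dv f+Z)$ is effective, and $\pi_\ast c$ has degree $\deg Z$. Near $y$ it equals $\dv\bar f_Y$ by \eqref{eq tame}. So $\bar f_Y$ is regular at $y$, and
\[
\operatorname{ord}_y\bar f_Y=\operatorname{mult}_yc\leqslant\operatorname{mult}_{\pi(y)}\pi_\ast c\leqslant\deg Z .
\]
Now consider a subspace of $\mathscr L(Z)$ of finite dimension $n$. Its elements which are integral at the generic point of $Y$ form a lattice, whose reduction is an $n$-dimensional $k$-subspace of $k(Y)$. By the inequality above this subspace injects into $\Ocal_{Y,y}/\mathfrak m_y^{\deg Z+1}$. This proves (1).

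For (2), choose $Z$ with $f_1,\dots,f_d\in\mathscr L(Z)$. Let $g\in\mathscr L(Z')$ for some $Z'$, and suppose that $1,g,\dots,g^{e-1}$ are linearly independent over $L(f_1,\dots,f_d)$. Counting monomials in $\mathscr L(mZ+eZ')$ gives
\[
e\binom{m+d}{d}\leqslant\binom{m\deg Z+e\deg Z'+d}{d}.
\]
Letting $m\to\infty$ we obtain $e\leqslant(\deg Z)^d$. This bound is independent of $g$, and the primitive element theorem concludes the proof.
\end{proof}

\begin{prop}\label{prop concave}
For $L$ large enough and $K$ small enough, $\Fcal^a$ and $U_K$ are pseudoconcave.
\end{prop}
\begin{proof}
For $\Fcal^a$, take $q$ and $W$ as in Lemma~\ref{lem big open}. Let $\Tfr$ be the normalisation, in $q^{-1}(\spe^{-1}W)$, of the open formal subscheme of $\widehat\PP^d$ defined by $W$. It is a good model if $L$ is large, and its special fibre is finite over $W$.

For $U_K$, let $q\colon\check\Fcal\to\PP^d$ be a finite linear projection and let $W$ be given by Lemma~\ref{lem big open}. The preimage of $\spe^{-1}W$ under $t=q\circ s$ is a quasi-compact open subset of the tower. So it is the preimage of a quasi-compact open subspace $T\subset U_K$, for $K$ small and $L$ large. Shrinking $K$ and enlarging $L$ once more, Lemma~\ref{lem approx} gives a good model $\Tfr$ of $T$ and a morphism $\pi=\bar t\colon\Tfr_k\to W$. It is separated because $T$ is, and surjective because $s$ maps onto $\check\Fcal^a$.

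It suffices to check the valuative criterion of properness at the generic point of each component $Y$ of $\Tfr_k$. Let $x\in T$ be the point which specialises to it. Let $O$ be a valuation ring of $k(Y)$ over $k$ whose centre on $\PP^d_k$ lies in $W$. As $U_K$ is partially proper, $O$ defines a specialisation $x'\in U_K$ of $x$. The map $\spe\circ t$ sends the lifts of $x'$ to the centre of $O$. Hence $x'\in T$, and $\spe(x')$ is a centre of $O$ on $\Tfr_k$.
\end{proof}

We fix such a $K$ for the rest of the paper, and we write $U=U_K$ and $\Mcal=\Mcal_K^+$.

\begin{lem}\label{lem invariants}
Every $\Gamma$-invariant meromorphic function on $\Fcal^a$ is constant. Every $\Gamma$-invariant meromorphic pluricanonical form of positive weight on $\Fcal^a$ is zero.
\end{lem}
\begin{proof}
By Lemma~\ref{lem Siegel}(2), the field $\Mer(\Fcal^a)$ is finite over the field $L(\Fcal)$ of rational functions. The minimal polynomial of an invariant function has $\Gamma$-invariant coefficients. They are constant, because $\Gamma$ is Zariski dense in $J$ and $J_L$ acts transitively on $\Fcal$. Likewise, the norm of a non-zero invariant form would be a non-zero $J_L$-invariant pluricanonical form on $\Fcal$. There is no such form, since the anticanonical bundle is ample.
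\end{proof}

\subsection{Algebraisation of the tower}

Put $\Kcal_{K'}=\Mer(U_{K'})$ and $\Kcal_\infty=\bigcup_{K'}\Kcal_{K'}$. The group $H$ acts smoothly on $\Kcal_\infty$, and $\Kcal_{K'}$ is the fixed field of $K'$. The field $L$ is algebraically closed in $\Kcal_\infty$. \emph{Until the end of \S\ref{ssect commensurator} we assume that $\Kcal_K\neq L$.}

\begin{prop}\label{prop fg}
The group $H$ acts faithfully on $\Kcal_\infty$. The field $\Kcal_K$ is finitely generated of transcendence degree $d$ over $L$, and it contains $d$ functions whose differentials on $U$ are generically independent.
\end{prop}
\begin{proof}
If $H$ acted trivially, every element of $\Kcal_K$ would descend along the \'etale covering $\Mcal\to\Fcal^a$ to a $\Gamma$-invariant meromorphic function. This contradicts Lemma~\ref{lem invariants}. As $H$ is simple, it acts faithfully. In particular $\Kcal_\infty/\Kcal_K$ is Galois with group $K$.

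Let $f_1,\dots,f_m\in\Kcal_K$ be a maximal family with generically independent differentials, and suppose that $m<d$. Choose a cofinal sequence of open normal subgroups $K_n\subset K$. By the first paragraph, away from a divisor the covering $U_{K_n}\to U$ is the covering of roots of a monic polynomial $P_n$ over $\Kcal_K$. We include the poles of the coefficients in this divisor. By Baire's theorem there is a classical point $x$ which lies on none of these countably many divisors, and at which the $f_i$ are holomorphic with independent differentials.

Let $B$ be a small disc through $x$ in the fibre of $(f_1,\dots,f_m)$. By maximality, the coefficients of every $P_n$ are constant on $B$. So the $K$-torsor is geometrically trivial over $B$, and $\KS$ vanishes on the tangent bundle of $B$. This contradicts versality. Hence $m=d$. Functions with independent differentials are algebraically independent, so Lemma~\ref{lem Siegel}(2) applies.
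\end{proof}

This proves Theorem~\ref{intro main}(2). Next we show that the infinite extension $\Kcal_\infty/\Kcal_K$ is ramified along only finitely many divisors. The use of logarithmic forms for this purpose is borrowed from Jouanolou \cite{Jouanolou}.

\begin{prop}\label{prop V}
There is a smooth affine variety $V$ over $L$ with function field $\Kcal_K$ such that:
\begin{enumerate}
\item the normalisation $V_\infty$ of $V$ in $\Kcal_\infty$ is a geometrically connected versal $K$-torsor over $V$;
\item the tautological meromorphic map from $U$ to $V$ restricts to an \'etale morphism $u\colon U^\circ\to V$ on the complement of a divisor, and $u^\ast V_\infty$ is the given $K$-torsor on $U^\circ$.
\end{enumerate}
\end{prop}
\begin{proof}
Start with any smooth affine model $V$ of $\Kcal_K$. By Proposition~\ref{prop fg} the map $u$ is defined and \'etale on $U^\circ=U\setminus Z$, for some reduced divisor $Z$. Let $K'\subset K$ be open and normal, and let $V_{K'}$ be the normalisation of $V$ in $\Kcal_{K'}$. The natural map $U_{K'}\times_UU^\circ\to V_{K'}\times_VU^\circ$ is a $K/K'$-equivariant map of finite normal coverings of $U^\circ$. It is generically a map of torsors, so it is an isomorphism. Hence the branch divisor of $V_{K'}\to V$ does not meet $u(U^\circ)$.

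We claim that only finitely many prime divisors of $V$ fail to meet $u(U^\circ)$. Suppose that $Z_1,Z_2,\dots$ is an infinite sequence of them. We take their closures in a smooth projective compactification $\overline V$. Every linear relation $\sum c_i[Z_i]=0$ in the finite-dimensional space $\mathrm H^1(\overline V,\Omega^1)$ gives a rational one-form $\eta$ which locally differs from $\sum c_i\,d\log g_i$ by a regular form, where $g_i$ is a local equation of $Z_i$. Looking at residues, we see that these forms span a space of infinite dimension.

Now $u$ extends to a morphism to $\overline V$ outside a subset of codimension two in $U$. So $u^\ast\eta$ is holomorphic on $U^\circ$ and has at most simple poles along $Z$. Write $\eta=\sum a_j\,df_j$ with $f_1,\dots,f_d$ as in Proposition~\ref{prop fg}. Then all $a_j$ lie in $\mathscr L(Z')$ for a divisor $Z'$ independent of $\eta$. This contradicts Lemma~\ref{lem Siegel}(1), and the claim follows.

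After shrinking $V$, purity of the branch locus shows that $V_\infty\to V$ is a $K$-torsor. It is de Rham by Theorem~\ref{thm RH}(1). It is versal over $u(U^\circ)$, hence over a dense Zariski open subset. We shrink $V$ and $U^\circ$ once more.
\end{proof}

\section{Complex uniformisation of the tower}

We fix an isomorphism of fields $\overline L\cong\CC$. Every complex variety or morphism is then defined over a finite extension of $L$.

Let $\Dcal=\prod_{\tau\in\Sigma}\Dcal_\tau$ be the Hermitian symmetric domain with compact dual $\Fcal(\CC)$. Let $A=\Aut(\Dcal)^\circ$, with Lie algebra $\afr=\bigoplus_{\tau\in\Sigma}\afr_\tau$. We fix a point $o\in\Dcal$. Its stabiliser $A_o$ is compact and connected. An \emph{$(A,\Dcal)$-structure} on a complex manifold is a holomorphic atlas with values in $\Dcal$ and with transition maps in $A$.

\subsection{The locally symmetric structure}

\begin{prop}\label{prop structure}
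The manifold $V(\CC)$ has an $(A,\Dcal)$-structure with the following properties.
\begin{enumerate}
\item Its volume is finite.
\item Let $\VV=\bigoplus_{\tau\in\Sigma}\VV_\tau$ be the local system with fibre $\afr$ defined by its holonomy. Every sub-local system of $\VV$ is a sum of some of the $\VV_\tau$.
\item Its pull-back to the tower $(V_{K'})$ is invariant under the birational action of $H$.
\end{enumerate}
\end{prop}
\begin{proof}
We use the following theorem of Mochizuki \cite[Thm.~1.4]{Mochizuki}. A logarithmic Higgs bundle on $\overline V$, with trivial parabolic structure, is polystable with vanishing Chern numbers if and only if it has an adapted pluriharmonic metric. On a stable bundle this metric is unique up to a scalar.

By Proposition~\ref{prop stable} the theorem applies to $\Ecal_\tau$ for $\tau\in\Sigma$. By uniqueness the grading is orthogonal. So we obtain a polarised complex variation of Hodge structure. It has unipotent local monodromy, and $\Ecal_\tau$ is the graded of its canonical extension. Its underlying local system is irreducible, by stability.

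The Lie bracket is a section of the polystable Higgs bundle $\mathcal Hom(\Ecal_\tau^{\otimes2},\Ecal_\tau)$ killed by $\theta$. So it spans a direct summand, and it is flat and killed by the adjoint $\theta^\ast$. Thus the operators $\theta(\xi)^\ast$ are derivations of degree one. By versality the $\theta(\xi)$ fill up $\ad\Ecal_\tau^{-1}$, so their adjoints fill up $\ad\Ecal^1_\tau$. These two subspaces generate $\ad\Ecal_\tau$, which is therefore stable under taking adjoints.

Taking minus the adjoint with respect to the flat polarisation form now defines a flat real form $\VV_\tau$ of the Lie algebra bundle. It has fibre $\afr_\tau$, and it carries a variation of Hodge structure classified by $\Dcal_\tau$. By Theorem~\ref{thm RH}(1) the structure group of $\Ecal_\tau$ is canonically reduced to the group of inner automorphisms. Hence the local period maps to $\Dcal$ are well defined up to $A$. Their derivative is $\KS$, so they form an $(A,\Dcal)$-structure.

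By the Schwarz lemma the induced metric is dominated by a metric of Poincar\'e type along the boundary, which gives (1). The $\VV_\tau$ are absolutely irreducible. They are pairwise non-isomorphic, since their Higgs fields have different kernels in $T_V$. This gives (2).

For (3), let $h\in H$. For $K'$ small, the projection and $h$ define two \'etale maps from a dense open subset $V'\subset V_{K'}$ to $V$. The two pull-backs of $V_\infty$ induce isomorphic $G(\Qp)$-torsors. Choose a normal crossings compactification of $V'$ to which both maps extend. By Theorem~\ref{thm RH}(2) the two pull-backs of $\Ecal_\tau$ are identified, and by Proposition~\ref{prop stable} they are stable. Both pulled back metrics are adapted, because canonical extensions of unipotent variations commute with pull-back. So they agree up to a scalar, and they define the same $(A,\Dcal)$-structure on $V'(\CC)$.
\end{proof}

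\subsection{Construction of a lattice}

Since $H$ acts only birationally, we first enlarge the frame bundle of the tower to a space on which it acts everywhere.

\begin{defn}
A \emph{chart} is a $\CC$-algebra embedding $\iota$ of $\Kcal_\infty\otimes_L\CC$ into the field of meromorphic functions on a ball $B\subset\Dcal$ around $o$, such that the induced meromorphic map from $B$ to $V(\CC)$ is a local isomorphism of $(A,\Dcal)$-manifolds outside a proper analytic subset. We denote by $\Xcal$ the set of charts up to shrinking $B$.
\end{defn}

We stress that one ball has to serve for all elements of $\Kcal_\infty$. For $a\in A$ close to $1$, the rule $g\mapsto\iota(g)\circ a$ defines a chart $\iota\cdot a$. This is a locally free local action of $A$, and it makes $\Xcal$ a manifold locally modelled on $A$, with uncountably many components. It is Hausdorff by the identity theorem. The vector fields of $\afr$ trivialise its tangent bundle and give it a volume form.

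By Propositions~\ref{prop fg} and~\ref{prop structure}(3), the group $H$ acts freely on $\Xcal$, commuting with the local action. By Galois theory $\Xcal/K$ is the set of restrictions of charts to $\Kcal_K\otimes\CC$. It is again a Hausdorff manifold, and $\Xcal\to\Xcal/K$ is a covering whose group is $K$ with the discrete topology.

Let $P\to V(\CC)$ be the principal $A_o$-bundle of germs of local isomorphisms $(\Dcal,o)\to V(\CC)$. As $V_\infty\to V$ is pro-\'etale, such a germ lifts to the whole tower on a fixed ball. So $P$ is an open subset of $\Xcal/K$. Its complement is locally the preimage of a proper analytic subset of $\Dcal$. It follows that $\Xcal/K$ is connected and has finite volume. The same holds for every open subgroup of $K$.

\begin{prop}\label{prop lattice}
There are a torsion-free arithmetic lattice $\Lambda\subset\Aut(\Dcal)$, a homomorphism $\Lambda\to K$, and an \'etale morphism of algebraic varieties
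\[
f\colon V_\CC\to Y\coloneqq\Lambda\backslash\Dcal
\]
with the following properties.
\begin{enumerate}
\item $V_{\infty,\CC}$ is the pull-back of the $K$-torsor on $Y$ defined by $\Lambda\to K$.
\item There is a subgroup $\Delta\subset A$ commensurating $\Lambda$, and a subgroup $\Lambda_0\subset\Lambda\cap\Delta$ of finite index in $\Lambda$ and of infinite index in $\Delta$, such that $\Lambda_0\to K$ extends to a homomorphism $\Delta\to K$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a connected component $\Omega$ of $\Xcal$. Let $\Pi\subset H$ be its stabiliser and put $\Lambda=\Pi\cap K$. Since $\Xcal/K'$ is connected for all $K'$, the group $\Pi$ is dense in $H$, and $\Omega/\Lambda=\Xcal/K$. As $H$ is not compact, $\Lambda$ has infinite index in $\Pi$.

\emph{Step 1: a real Lie group.} The diffeomorphisms of $\Omega$ which preserve the vector fields of $\afr$ form a Lie group, which acts freely and properly \cite[Thm.~I.3.2]{Kobayashi}. Let $\overline\Pi$ be the closure of $\Pi$ in this group, and let $S$ be its identity component. Then $\Omega$ is a principal $\overline\Pi$-bundle. Since $\Omega/\Lambda$ has finite volume, $\Lambda$ is a lattice in $\overline\Pi$. As $S$ is open and normal, $\Lambda\cap S$ is a lattice in $S$ and $\Lambda S$ has finite index in $\overline\Pi$. In particular $S\neq1$, for otherwise $\Lambda$ would have finite index in $\Pi$.

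The germs of vector fields commuting with the local action of $A$ form a local system, whose restriction to $P$ is the pull-back of $\VV$. The Lie algebra of $S$ is a $\Lambda$-stable space of global sections of this local system over $\Omega$. So it defines a sub-local system of $\VV$. By Proposition~\ref{prop structure}(2) this is $\bigoplus_{\tau\in I}\VV_\tau$ for a non-empty subset $I\subset\Sigma$. Thus $S$ is semisimple without compact factors, and its symmetric space is $\Dcal_I=\prod_{\tau\in I}\Dcal_\tau$.

Every point of $\Omega$ identifies $\Lie S$ with $\bigoplus_{\tau\in I}\afr_\tau$, so that $o$ determines a point of the symmetric space of $S$. This gives a map $\Omega\to\Dcal_I$. It is equivariant for $\overline\Pi$, which acts on $\Dcal_I$ through conjugation on $S$. It is $A_o$-invariant, and in a chart it is induced by the projection $\Dcal\to\Dcal_I$.

\emph{Step 2: the map $f$.} The group $\Pi_1=\Pi\cap S$ is a non-trivial normal subgroup of $\Pi$. So its closure in $H$ is normal, and therefore equal to $H$. An element of $\Pi$ which centralises $S$ is thus central in $H$, hence trivial. So $\Pi$ acts faithfully on $\Dcal_I$.

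The image of $\Lambda\cap S$ in $\Ad(S)$ is a lattice with discrete normaliser \cite[Cor.~5.17]{Raghunathan}, and $\Lambda$ normalises it. Hence $\Lambda$ is a torsion-free lattice in $\Aut(\Dcal_I)$. The map of Step~1 descends to a holomorphic submersion $f\colon V(\CC)\to\Lambda\backslash\Dcal_I$. By construction the torsor $V_\infty(\CC)$ is induced, through $\Lambda\subset K$, from the pull-back of the covering $\Dcal_I\to\Lambda\backslash\Dcal_I$.

\emph{Step 3: arithmeticity.} We have $H=\Pi_1K$ and $\Pi_1\cap K=\Lambda\cap S$. So $\Pi_1$ is a lattice in $\Ad(S)\times H$. It is irreducible because it injects into $H$, and the product has rank at least two. By Margulis' arithmeticity theorem \cite[Ch.~IX, \S1]{Margulis} there are a number field $F'$, an adjoint absolutely simple $F'$-group $\mathbf H$ and a place $v\mid p$ with the following property. Up to finite index, $\Ad(S)$ is the product of the non-compact archimedean factors of $\mathbf H$ and $H$ is $\mathbf H(F'_v)$, in such a way that $\Pi_1$ is commensurable with the group of points of $\mathbf H$ which are integral away from $v$.

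Hence $\Lambda$ is arithmetic. Put $\Delta=\mathbf H(F')\cap(\Ad(S)\times K)$, and let $\Lambda_0$ be its intersection with $\Lambda\cap S$ inside $\Ad(S)\times K$. The group $\Delta$ injects into $\Ad(S)$ and commensurates $\Lambda$. By weak approximation it is unbounded at some auxiliary finite place, so it contains $\Lambda_0$ with infinite index.

\emph{Step 4: $I=\Sigma$.} By the theorems of Baily-Borel and Borel \cite{Borel}, the quotient $\Lambda\backslash\Dcal_I$ and the map $f$ are algebraic. If $I\neq\Sigma$, then a fibre of $f$ contains a smooth algebraic curve. The torsor $V_\infty$ is geometrically trivial over this curve, so $\KS$ vanishes on its tangent bundle. This contradicts versality. Hence $I=\Sigma$ and $f$ is \'etale.
\end{proof}

\section{The commensurator of the uniformising group}

\subsection{Hecke correspondences away from $p$}\label{ssect commensurator}

We enlarge $L$ so that $Y$ and $f$ are defined over it. Let $\Mcal^\circ\subset\Mcal$ be the preimage of $U^\circ$. It is the complement of a divisor, so it is geometrically connected. Let
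\[
w\colon\Mcal^\circ\to U^\circ\xrightarrow{u}V\xrightarrow{f}Y
\]
be the composite, which is \'etale and $\Gamma$-invariant.

For $\delta\in\Delta$ put $Y_\delta=(\Lambda_0\cap\delta^{-1}\Lambda_0\delta)\backslash\Dcal$. Let $p_1,p_2\colon Y_\delta\to Y$ be the finite \'etale maps induced by $1$ and $\delta$. The image of $Y_\delta$ in $Y\times Y$ is irreducible of dimension $d$, and it determines the double coset $\Lambda\delta\Lambda$. Put
\[
V_\delta=V\times_{Y,p_1}Y_\delta\times_{p_2,Y}V .
\]

\begin{lem}\label{lem same torsor}
The two pull-backs of $V_\infty$ to $V_\delta$ are isomorphic $K$-torsors over a finite extension of $L$.
\end{lem}
\begin{proof}
By Proposition~\ref{prop lattice} they are isomorphic over $\overline L$. On each component of $V_\delta$ the geometric monodromy group is open in $K$, so its centraliser is trivial. Hence the isomorphism is unique, and it descends to any field of definition of $V_\delta$ and its two projections.
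\end{proof}

\begin{lem}\label{lem return}
There are infinitely many double cosets $\Lambda\delta\Lambda$ with $\delta\in\Delta$ for which $\Mcal^\circ\times_YY_\delta\times_Y\Mcal^\circ$ is non-empty.
\end{lem}
\begin{proof}
Let $Q\subset Y_C$ be the image of the set of distinguished points of $V_C$. It is finite by Proposition~\ref{prop finite}.

We claim that $Q$ is stable under all the correspondences $Y_\delta$. Let $z\in Y_{\delta,C}$ with $p_1(z)=f(x)$ for a distinguished point $x$. Then $r(p_2(z))=d$, so $p_2(z)$ lies in the Zariski open subset $f(V)$, say $p_2(z)=f(x')$. There is a point of $V_{\delta,C}$ over $(x,z,x')$. So $x'$ is distinguished by Lemma~\ref{lem same torsor}, which proves the claim.

Next, $Q$ meets the image of $w$. Indeed, choose a point of $\check\Fcal$ which specialises to a generic point of the special fibre of the closure of $\check\Fcal$ in $\PP(\bigwedge^d\gfr^\circ)$. It is admissible by Lemma~\ref{lem big open}, so it lifts to $\Mcal^+_\infty$. The resulting point of $\Mcal_C$ is distinguished, and therefore lies in $\Mcal_C^\circ$. Let $\xi\in Q$ be its image.

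Let $\widehat Y=\varprojlim\Lambda'\backslash\Dcal$, where $\Lambda'$ runs through the subgroups of finite index in $\Lambda_0$. Let $\widehat\Delta$ be the completion of $\Delta$ with respect to these subgroups. It is a non-compact, locally profinite group with compact open subgroup $\widehat\Lambda_0$, and it acts on $\widehat Y$. By the claim it preserves the preimage of $Q$ in $\widehat Y_C$. As $Q$ is finite, $\widehat\Lambda_0$ has only finitely many orbits in this preimage.

So the stabiliser of a point over $\xi$ is cocompact in $\widehat\Delta$. It therefore meets infinitely many double cosets $\widehat\Lambda_0\delta\widehat\Lambda_0$ with $\delta\in\Delta$. For each such $\delta$ there is a point of $Y_{\delta,C}$ over $(\xi,\xi)$.
\end{proof}

\begin{lem}\label{lem j}
Let $Z$ be a smooth connected rigid space over a finite extension of $L$. Let $z_1,z_2\colon Z\to\Mcal$ be \'etale morphisms along which the $K$-torsor $\Mcal^+_\infty\to\Mcal$ has isomorphic pull-backs. Then $z_2=j\circ z_1$ for some $j\in J^+$.
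\end{lem}
\begin{proof}
Let $Z_\infty$ be the common pull-back. The $z_i$ lift to $K$-equivariant maps $Z_\infty\to\Mcal_\infty^+$. The two lifts have the same composite with $s$, because the Hodge-Tate map depends only on the torsor. By \S\ref{ssect LSV}(b) they differ by a continuous map $|Z_\infty|\to J^+$. This map is $K$-invariant, so it factors through the connected space $|Z|$. As $J^+$ is totally disconnected, it is constant.
\end{proof}

\begin{thm}\label{thm main}
If $\Mer(U)\neq L$, then $\Gamma$ is arithmetic.
\end{thm}
\begin{proof}
Let $\Gamma^+\subset J^+$ be the group of those $j$ for which $w\circ j=w$ wherever both sides are defined. It contains $\Gamma$. We claim that it is discrete. After enlarging $L$, there is a non-empty affinoid open subset of $\Mcal^\circ$ on which $w$ is an open immersion. Its stabiliser in $J^+$ is open. An element of $\Gamma^+$ in this stabiliser acts trivially on the affinoid, hence on $\Fcal$, and so is trivial. Thus $\Gamma^+$ is a lattice, and it contains $\Gamma$ with finite index.

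Let $\delta$ be as in Lemma~\ref{lem return}. We work over a finite extension of $L$ as in Lemma~\ref{lem same torsor}. Let $Z$ be a connected component of $\Mcal^\circ\times_YY_\delta\times_Y\Mcal^\circ$, with projections $z_1,z_2$ to $\Mcal^\circ$. It maps to $V_\delta$. So by Proposition~\ref{prop V}(2) and Lemmas~\ref{lem same torsor} and~\ref{lem j}, we have $z_2=j\circ z_1$ for some $j=j_\delta\in J^+$.

Let $N$ be the connected component of $\Mcal^\circ\times_{Y,p_1}Y_\delta$ to which $Z$ maps, and let $\operatorname{pr}\colon N\to\Mcal^\circ$ be the projection. It is finite, \'etale and surjective. On the image of $Z$, which is open in $N$, we have
\begin{equation}\label{eq continuation}
p_2=w\circ j\circ\operatorname{pr}.
\end{equation}
The right hand side is defined on the complement of a divisor in $N$, and this complement is connected. By the identity theorem, \eqref{eq continuation} holds on all of it.

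The group $\Gamma$ acts on $\Mcal^\circ\times_YY_\delta$ through the first factor, leaving $p_2$ invariant. As this space has finitely many components, a subgroup $\Gamma'$ of finite index preserves $N$. By \eqref{eq continuation} the map $w\circ j$ is $\Gamma'$-invariant, that is, $j\Gamma'j^{-1}\subset\Gamma^+$. Both groups are lattices, so the index is finite. Hence $j$ commensurates $\Gamma$.

Equation \eqref{eq continuation} also shows that the image of $Y_\delta$ in $Y\times Y$ is the Zariski closure of the image of $(w,w\circ j)$. So the coset $\Gamma j_\delta$ determines $\Lambda\delta\Lambda$. By Lemma~\ref{lem return}, the group $\Gamma$ has infinite index in its commensurator. By Margulis' criterion, a finitely generated lattice with this property in a non-compact simple group over a local field is arithmetic \cite[Ch.~IX, \S1]{Margulis}.
\end{proof}

Together with Proposition~\ref{prop fg}, this proves Theorem~\ref{intro main}.

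\subsection{Consequences}\label{ssect consequences}

\begin{proof}[Proof of Corollary~\ref{intro cor}]
Part (1) is immediate from Theorem~\ref{intro main}, since a non-constant rational function restricts to a non-constant meromorphic function.

For (2), suppose that $\eta$ is a non-zero meromorphic pluricanonical form of positive weight on some $U_{K'}$. By Theorem~\ref{intro main} we have $\Kcal_\infty=L$. So $h\mapsto h^\ast\eta/\eta$ is a character of $H$, and it is trivial because $H$ is simple. Hence $\eta$ descends to a $\Gamma$-invariant form on $\Fcal^a$. This contradicts Lemma~\ref{lem invariants}.

For (3), let $G_1$ be the group of the Rapoport-Zink datum. If a component of $\Gamma\backslash\Mfr$ were such a completion, its generic fibre would be an open subspace of an algebraic variety. It would thus carry a meromorphic function which is non-constant on some geometric component.

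By \cite[Thm.~1.2]{GLX}, a geometric component of the infinite level space for $G_1$ is a torsor over $\Fcal^a$ under the image of $G^{\rm sc}(\Qp)$ in $G_1(\Qp)$. This group is a finite extension of $H$. So each geometric component of the generic fibre of $\Mfr$ is finite \'etale over a component of the adjoint local Shimura variety at a suitable level, and the same holds for the quotients by $\Gamma$. Some coefficient of the characteristic polynomial of our function is then non-constant, which contradicts Theorem~\ref{intro main}.
\end{proof}

\appendix

\section{Newton strata of codimension one}

The following estimate was used in Lemma~\ref{lem big open}, for the groups $G$ and $J$.

\begin{applem}\label{lem appendix}
Let $G'$ be an adjoint, $\Qp$-simple, isotropic group, and let $b'\in B(G')$ be a non-trivial class with trivial Kottwitz invariant. Then $\langle2\rho,\nu_{b'}\rangle\geqslant2$.
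\end{applem}
\begin{proof}
By Shapiro's lemma, which does not change $\langle2\rho,\nu_{b'}\rangle$, we may replace $G'$ by an absolutely simple group over a finite extension $F$ of $\Qp$. Being adjoint, $G'$ is the twisted centraliser of a basic class $b_0$ for its quasi-split inner form $G^\ast$. Then $b'$ corresponds to a non-basic class $b^\ast\in B(G^\ast)$, with the same Newton point $\nu$ as $b'$ and the same Kottwitz invariant as $b_0$.

The number $\langle2\rho,\nu\rangle$ is the degree of the positive slope part of the adjoint isocrystal. Each isoclinic summand contributes a positive integer. Suppose that $\langle2\rho,\nu\rangle=1$. Then $\nu$ takes a single non-zero value on the positive roots. So it is a multiple of the minuscule coweight attached to a simple root $\alpha$, and $\alpha$ is fixed by the Galois group.

Let $\omega$ be the fundamental weight attached to $\alpha$, and let $e$ be its order modulo the root lattice. The class $b^\ast$ comes from the Levi subgroup centralising $\nu$, of which $e\omega$ is an $F$-rational character. So $\langle e\omega,\nu\rangle$ is a positive integer. The sum of the roots which are positive on $\nu$ is $h\omega$, where $h$ is the dual Coxeter number. Hence $1=h\langle\omega,\nu\rangle\geqslant h/e$.

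In types $B_n$ and $C_n$ ($n\geqslant2$), $D_n$ ($n\geqslant4$), $E_6$ and $E_7$ we have $h=2n-1$, $n+1$, $2n-2$, $12$, $18$ and $e\leqslant2$, $2$, $4$, $3$, $2$ respectively. So $h>e$, and these types are excluded.

In type $A_{n-1}$, if $\alpha$ is the $m$-th simple root, then $h=n$ and $e=n/\gcd(m,n)$. So $m$ is prime to $n$. As $\alpha$ is fixed by the Galois group, this forces $G^\ast=\mathrm{PGL}_n$. The class $b^\ast$ is represented by a sum of two isoclinic isocrystals, of ranks $m$ and $n-m$ and of degrees $a_1$ and $a_2$, with $a_1(n-m)-a_2m=1$. Thus $a_1+a_2$ is prime to $n$. It follows that $b_0$ is represented by a simple isocrystal, so that $G'$ is anisotropic. This is a contradiction.
\end{proof}

\end{document}
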